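\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{re}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\bar\epsilon}
\newcommand{\bn}{\bar\eta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Critical scattering for the inhomogeneous NLS equation]{Global well-posedness and scattering in the critical Sobolev space for the non-radial inhomogeneous NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

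\begin{abstract}
We study the defocusing inhomogeneous nonlinear Schr\"odinger equation
\[
iu_t+\Delta u-|x|^{-b}|u|^\alpha u=0,\qquad x\in\R^2,\quad 1<b<2,
\]
at the scaling regularity $s_c=1-\frac{2-b}{\alpha}$, which no conserved quantity controls. For the cubic equation we show that every initial datum in $\dot H^{s_c}(\R^2)$ generates a global solution that scatters. We assume no symmetry, smallness, finiteness of the mass or a priori bound. For every even $\alpha$ we obtain global well-posedness in $\dot H^{s_c}$ and scattering in $H^{s_c}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and motivation}
This paper concerns the defocusing inhomogeneous nonlinear Schr\"odinger equation
\begin{equation}\label{INLS}\tag{INLS}
iu_t+\Delta u-|x|^{-b}|u|^\alpha u=0,\qquad u(0)=u_0,
\end{equation}
for $u:\R\times\R^N\to\mathbb C$ and $0<b<\min\{2,N\}$. The planar cubic case models a laser beam in a medium whose Kerr coefficient varies across the beam. The scaling of the equation preserves the $\dot H^{s_c}$ norm, where $s_c=\frac N2-\frac{2-b}\alpha$.

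The Cauchy problem in $H^1$ was solved by Genoud and Stuart \cite{GS}, and the fractional theory was begun by Guzm\'an \cite{Gu}. Campos, Correia and Farah \cite{CCF} proved local well-posedness in $\dot H^{s_c}$ for a wide range of parameters, with global existence for small data. The basic question left by that theory is whether \emph{all} data in $\dot H^{s_c}$ give global solutions that scatter. Large data results are available when the critical norm is controlled by the mass \cite{LMZ} or by the energy \cite{GM,YZL}. For $0<s_c<1$ they are available in $H^1$; see for instance \cite{Dinh}.

The same question is a long-standing problem for $b=0$. Kenig and Merle \cite{KM} and Murphy \cite{Mu} proved scattering, in various cases, under the assumption that the critical norm stays bounded. The methods of Bourgain \cite{Bo} and of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} give unconditional results in $H^s$ for some $s<1$. Su and Zhao \cite{SZ} and Wang \cite{Wa} recently reached every $s>s_c$, for the cubic equation on $\R^3$ and for algebraic nonlinearities on $\R^2$ respectively. At the endpoint, Chen, Shen, Su, Wu and Zhao \cite{CSSWZ} proved scattering for the cubic equation with \emph{radial} data in $\dot H^{1/2}(\R^3)$.

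Here we answer the question without symmetry for a family of equations that covers every $s_c\in(\frac12,1)$. To our knowledge, this is the first scattering theorem for arbitrary data in the critical Sobolev space of an intercritical Schr\"odinger equation.

\subsection{Statement of the results}
Let $N=2$. A solution on an interval $I$ is a function $u\in C(I;\dot H^{s_c})$ that satisfies Duhamel's formula and belongs to $S(J)$ for every compact $J\subset I$, where
\[
S(J)=L^{q}\big(J;L^{\alpha+2}(|x|^{-b}dx)\big),\qquad q=\frac{\alpha(\alpha+2)}{2-b}.
\]

\begin{theorem}[Scattering in $\dot H^{s_c}$]\label{T1}
Let $N=2$, $\alpha=2$ and $1<b<2$. For every $u_0\in\dot H^{b/2}(\R^2)$, equation \eqref{INLS} has a unique global solution. It belongs to $L^\infty(\R;\dot H^{b/2})\cap S(\R)$, and there are $u_\pm\in\dot H^{b/2}$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^{b/2}}=0.
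\]
\end{theorem}

The first half of the proof applies to all even powers.

\begin{theorem}[Global well-posedness for even powers]\label{T2}
Let $N=2$, $\alpha\in\{2,4,6,\dots\}$ and $1<b<2$.
\begin{itemize}
\item[(a)] For every $u_0\in\dot H^{s_c}(\R^2)$, equation \eqref{INLS} has a unique global solution. For every compact interval $J$, the map $u_0\mapsto u$ is continuous from $\dot H^{s_c}$ to $C(J;\dot H^{s_c})\cap S(J)$.
\item[(b)] If $u_0\in H^{s_c}(\R^2)$, then $u\in S(\R)$ and $u$ scatters in $H^{s_c}$ in both time directions.
\end{itemize}
\end{theorem}

There are two difficulties, one at each end of the spectrum. The first is that the energy is infinite. We show that a truncated energy of size $\epsilon^2$ stays of that size for a time $\exp(\epsilon^{-2-\delta})$. Since the dyadic pieces of $u_0$ are square summable, there are truncation frequencies $\Lambda$ for which $\epsilon^2\lesssim1/\log\Lambda$, and this time is then long enough.

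The radial argument of \cite{CSSWZ} is the closest precedent for this step. It already combines Duhamel formulas from both ends of the time interval, a nonlinear approximation with exponentially small tails, and a pigeonhole choice of the cutoff. It works with spatial frequencies in the radial variable. We truncate the \emph{time} frequency, an operation that commutes with the singular coefficient, and we separate incoming from outgoing waves by half-planes, in the spirit of Enss \cite{En}.

The second difficulty is that the mass is infinite. In \cite{CSSWZ} this is handled by the pseudoconformal energy and radial estimates. Our argument is different. A Strichartz estimate for exterior regions, which needs no information on the equation in the interior, controls the solution away from the origin by its mass alone. An iteration of the Morawetz inequality then shrinks the region where the solution is nonlinear.

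\begin{re}
The condition $b>1$ makes the nonlinearity a short-range perturbation of high frequency waves. Evenness of $\alpha$ makes it analytic. We need $\alpha=2$ in Theorem \ref{T1} because the equation is then mass-critical away from the origin. We do not treat $b\le1$, non-even powers, or scattering for infinite mass when $\alpha\ge4$.
\end{re}

\begin{re}
In the plane, the local theory of \cite{CCF} requires $b+s_c<2$, which means $b<4/3$ for the cubic equation. We construct the solutions independently of it. Only continuity of the flow is asserted, so our results do not involve the question of smooth dependence discussed in \cite{CCF}; for that question in one dimension, see \cite{BCN}.
\end{re}

Section \ref{Pre} contains the linear and nonlinear tools. Theorem \ref{T2} is proved in Section \ref{GWP} and Theorem \ref{T1} in Section \ref{Scat}.

\section{Preliminaries}\label{Pre}

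\subsection{Notation}
From now on $N=2$, $1<b<2$ and $\alpha$ is even. Implicit constants may depend on $b$ and $\alpha$. Set
\[
s=s_c,\quad m=\alpha+2,\quad\gamma=\frac{2-b}m,\quad\theta=1-\gamma,\quad p=\frac2\theta,\quad q=\frac\alpha\gamma,\quad\delta=\frac{b-1}{100}.
\]
Then $\frac12<s<\theta<1$, $\gamma<\frac1m$, $2<p<q$ and $2(\alpha+1)<q$. Let $Y=L^m(|x|^{-b}dx)$ and let $Y'$ be its dual for the $L^2$ pairing. In mixed norms the time variable comes first. Thus $S=L^qY$, and we put
\[
X=L^2Y\cap L^pY,\qquad X'=L^2Y'+L^{p'}Y'.
\]
The nonlinearity $F(u)=|x|^{-b}|u|^\alpha u$ is a bounded homogeneous polynomial of degree $\alpha+1$ in $(u,\bar u)$ from $Y$ to $Y'$. Data in $H^1$ generate global solutions in $C(\R;H^1)$, which conserve the mass and the energy $E(u)=\frac12\|\nabla u\|_2^2+\frac1m\|u\|_Y^m$; see \cite{GS}. We call them $H^1$ solutions. We write
\[
\cL=i\partial_t+\Delta,\qquad\cD_{t_0}G(t)=-i\int_{t_0}^te^{i(t-t')\Delta}G(t')\,dt',\qquad\cD=\cD_{-\infty}.
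\]
The rescaled function is $u^\lambda(t,x)=\lambda^{s-1}u(t/\lambda^2,x/\lambda)$, and $B_R=\{|x|<R\}$.

Fix an even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with $\sqrt\chi$ smooth. Define
\[
\chi_R(x)=\chi(|x|/R),\qquad P_{\le\lambda}=\chi(-\Delta/\lambda^2),\qquad Q_{\le\tau}=\chi(i\partial_t/\tau),
\]
and $P_{>\lambda}=1-P_{\le\lambda}$, $Q_{>\tau}=1-Q_{\le\tau}$, $Q_\tau=Q_{\le\tau}-Q_{\le\tau/2}$. We abbreviate $Q=Q_{\le1}$ and $P=P_1=P_{\le1}$, and set $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ for $\lambda\ge2$. On free waves, $Q_{\le\lambda^2}$ and $P_{\le\lambda}$ agree. Sums over frequencies are dyadic. Finally, let
\[
c_\lambda(\phi)=\lambda^s\|\min(1,|\xi|/\lambda)^\theta\hat\phi\|_2,\qquad K(\phi)=\|\min(1,|\xi|)\hat\phi\|_2^2+\|P\phi\|_Y^m .
\]
Since $0<s<\theta$, we have $\sum_{\lambda\in2^{\mathbb Z}}c_\lambda(\phi)^2\sim\|\phi\|_{\dot H^s}^2$.

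\subsection{Linear estimates}

\begin{lem}[Weighted Strichartz estimates]\label{Str}
We have $\dot H^\theta\subset Y$, $Y'\subset\dot H^{-\theta}$, and
\begin{align*}
\|e^{it\Delta}\phi+\cD G\|_{L^pY\cap L^\infty L^2}&\lesssim\|\phi\|_2+\|G\|_{L^{p'}Y'},\\
\|e^{it\Delta}\phi+\cD G\|_{S}&\lesssim\|\phi\|_{\dot H^s}+\|G\|_{L^{q/(\alpha+1)}Y'}.
\end{align*}
Moreover, for each $G\in L^1([0,T];Y')$ there is $t_0\in[T/2,T]$ such that
\begin{equation}\label{past}
\|\cD(\one_{[0,t_0]}G)\|_{S([t_0,\infty))}\lesssim T^{1/q-\theta}\|G\|_{L^1Y'}.
\end{equation}
\end{lem}

\begin{proof}
The embeddings are the Hardy--Sobolev inequality and its dual. Pitt's inequality $\||\xi|^{-b/m}\hat G\|_m\lesssim\||x|^{b/m}G\|_{m'}$ (see \cite{Be}) and the formula for the free propagator give $\|e^{it\Delta}\|_{Y'\to Y}\lesssim|t|^{-\theta}$. The Hardy--Littlewood--Sobolev inequality and the $TT^*$ argument yield the first estimate and the bound for $\cD G$ in the second. For the free wave in the second, interpolate between $L^2\to L^pY$ and $\dot H^\theta\to L^\infty Y$. The left side of \eqref{past} is at most $C\int_0^{t_0}(t_0-t')^{1/q-\theta}\|G(t')\|_{Y'}dt'$, and it suffices to average in $t_0$.
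\end{proof}

\begin{lem}[Sharp time cutoffs]\label{Cut}
Let $J$ be an interval, $d(t)=\operatorname{dist}(t,\partial J)$, $n\ge0$ and $\tau\le1$. If $k$ takes values in a Banach space $B$ and $\int_t^{t+1}\|k\|_B\le\la d(t)\ra^n$ for all $t$, then
\[
\|[\one_J,Q_{\le\tau}]k\|_{L^1B\cap L^\infty B}\lesssim_n\tau^{-n-1}.
\]
If $k$ has time frequencies in $[-\tau,\tau]$, this commutator equals $Q_{>\tau}(\one_Jk)$.
\end{lem}

\begin{proof}
The kernel of the commutator is $O(\tau\la\tau(t-t')\ra^{-n-3})$ and vanishes unless $|t-t'|\ge\max(d(t),d(t'))$. The norm at time $t$ is therefore $O(\tau^{-n}\la\tau d(t)\ra^{-2})$. The last assertion follows from $Q_{\le\tau}k=k$.
\end{proof}

For $\nu\in\{\pm e_1,\pm e_2\}$ fix $\omega_\nu\in C_c^\infty(\{\xi\cdot\nu>\frac14\})$ with $\sum_\nu\omega_\nu=1$ on $\frac12\le|\xi|\le2$. Let $\Pi_{\nu,\tau}=\omega_\nu(D/\sqrt\tau)$ and $\Pi_\tau=\sum_\nu\Pi_{\nu,\tau}$. The operator $\cL$ is elliptic on the support of $Q_\tau(1-\Pi_\tau)$, so that
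\begin{equation}\label{ell}
Q_\tau u=\cE_\tau\cL u+Q_\tau\Pi_\tau u,\qquad\cE_\tau=\cL^{-1}Q_\tau(1-\Pi_\tau).
\end{equation}
Here $\cE_\tau$ is a convolution in $t$ with spatial multipliers whose symbols satisfy
\begin{equation}\label{sym}
|\cE_\tau(t,\xi)|\lesssim\tau\la\tau t\ra^{-2}(\tau+|\xi|^2)^{-1}.
\end{equation}

\begin{lem}[Smoothing]\label{Smo}
For all $\tau,\lambda>0$,
\begin{gather}
\|\Pi_{\nu,\tau}\cD_{\pm\infty}G\|_{L^2Y}+\|\cE_\tau G\|_{L^2Y}\lesssim\tau^{-\gamma}\|G\|_{L^2Y'},\label{sm1}\\
\|e^{it\Delta}P_{>\lambda}\phi\|_{L^2Y}\lesssim\lambda^{-\gamma}\|P_{>\lambda}\phi\|_2.\label{sm2}
\end{gather}
For $\tau\le1$,
\begin{equation}\label{sm3}
\|Q_{>\tau}(e^{it\Delta}\phi+\cD f+\cD G)\|_X\lesssim_\tau\|P_{>\sqrt\tau}\phi\|_2+\|c_1(f)\|_{L^1_t}+\|Q_{>\tau}G\|_{X'}.
\end{equation}
\end{lem}

\begin{proof}
In \eqref{sm1} we may take $\tau=1$ by scaling. By \eqref{sym}, $\cE_1$ maps $L^2\dot H^{-\theta}$ to $L^2\dot H^\theta$. Let $A=\omega(D)\cD_{\pm\infty}$ with $\omega\in C_c^\infty(\{\xi_1>0\})$, and let $R,R'\ge1$. The estimate of Kenig, Ponce and Vega \cite{KPV},
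\[
\|\partial_1\cD_{\pm\infty}G\|_{L^\infty_{x_1}L^2_{t,x_2}}\lesssim\|G\|_{L^1_{x_1}L^2_{t,x_2}},
\]
shows that $\one_{B_R}A\one_{B_{R'}}$ has norm $O((RR')^{1/2})$ on $L^2L^2$. Its kernel is $O(\la t\ra^{-1})$, and $O(|t|^{-2})$ for $|t|\ge C(R+R')$. Hence its norm from $L^2L^1$ to $L^2L^\infty$ is $O(\log(2RR'))$. By interpolation, its norm from $L^2L^{m'}$ to $L^2L^m$ is $O((RR')^{1/m}\log(2RR'))$.

Since $b>1$, we can multiply by $(RR')^{-b/m}$ and sum over dyadic $R,R'$. This gives \eqref{sm1} with $\la x\ra$ in place of $|x|$ in the weights. The operator $A$ is unchanged by composition on both sides with a suitable Schwartz convolution, and such a convolution maps $L^m(\la x\ra^{-b}dx)$ into $Y$. This proves \eqref{sm1}. The $TT^*$ argument and a dyadic sum give \eqref{sm2}.

By \eqref{ell} and \eqref{sm1}, $Q_{\tau'}\cD$ has norm $O(\tau'^{-\gamma})$ from $L^2Y'$ to $L^2Y$. By Bernstein's inequality in time, it has norm $O(\tau'^{-\gamma/2})$ from $L^2Y'$ to $L^pY$ and from $L^{p'}Y'$ to $L^2Y$. Summing over $\tau'\ge\tau$ and using Lemma \ref{Str} for $L^{p'}Y'\to L^pY$, we bound the contribution of $G$ in \eqref{sm3}. That of $\phi$ follows from \eqref{sm2} and Lemma \ref{Str}. For $f$, by Minkowski's inequality it suffices to show that $\|Q_{>\tau}(\one_{t>0}e^{it\Delta}\phi)\|_X\lesssim_\tau c_1(\phi)$. Use \eqref{sm2} and Lemma \ref{Str} for $P_{>\sqrt\tau/2}\phi$, and Lemma \ref{Cut} for $P_{\le\sqrt\tau/2}\phi$.
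\end{proof}

The next operator solves for incoming waves from the past and for outgoing waves from the future:
\begin{equation}\label{defT}
\cT_\tau=\cE_\tau+\sum_\nu Q_\tau\big(\one_{x\cdot\nu<0}\Pi_{\nu,\tau}\cD_{-\infty}+\one_{x\cdot\nu\ge0}\Pi_{\nu,\tau}\cD_{+\infty}\big).
\end{equation}
Fix $r_0\in(1,2/b)$ and let $\|G\|_V=\|G\|_{L^{r_0}(B_1)}+\||x|^{1+\delta}G\|_{L^2(B_1^c)}$. Note that $V\subset L^1\cap L^{r_0}$.

\begin{lem}[Incoming and outgoing waves]\label{Enss}
For $\tau=\lambda^2\le1$, the operator $\cT_\tau$ is a convolution in time with a kernel $\cT_\tau(t)$ such that
\[
\int_\R\big(\|\cT_\tau(t)\|_{V\to L^\infty}+\lambda\|\cT_\tau(t)\|_{V\to L^2}\big)\,dt\lesssim\log(2/\tau).
\]
\end{lem}

\begin{proof}
For $\cE_\tau$, use \eqref{sym} and $\hat G\in L^\infty\cap L^{r_0'}$. By symmetry, and since $Q_\tau$ has an integrable kernel, it remains to consider $\one_{x\cdot\nu<0}\Pi_{\nu,\tau}e^{it\Delta}G$ for $t>0$ and $\|G\|_V\le1$, in the norm $\|\cdot\|_\infty+\lambda\|\cdot\|_2$. For $t\le4\lambda^{-2}$, Bernstein's inequality gives $O(\lambda^2)$.

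Let $t>4\lambda^{-2}$. The part of $G$ in $|y|>\lambda t/4$ contributes $O(\lambda(\lambda t)^{-1-\delta})$. If $|y|\le\lambda t/4$ and $x\cdot\nu<0$, then $|x-y-2t\xi|\gtrsim\lambda t+|x-y|$ on the support of the symbol. The kernel is thus $O(\lambda^2(\lambda^2t+\lambda|x-y|)^{-3})$, and this part contributes $O(\lambda^2(\lambda^2t)^{-2})$. All three bounds have time integral $O(1)$.
\end{proof}

\subsection{Estimates in exterior regions}
Let $\Omega_R=\{\max(|x_1|,|x_2|)>R\}$. The next lemma assumes nothing about $\cL k$ outside $\Omega_R$. The passage from local smoothing to Strichartz estimates follows Staffilani and Tataru \cite{ST}.

\begin{lem}[Exterior Strichartz estimate]\label{Ext}
Let $|J|\le1$, $0<\rho\le1$, $k\in C(J;L^2)$ and $\|k\|_{L^\infty L^2}\le M$. Then
\[
\|k\|_{L^3(J;L^6(\Omega_{R+\rho}))}^3\lesssim\rho^{-2}M^3+M^2\|\cL k\|_{L^1(J;L^2(\Omega_R))}.
\]
\end{lem}

\begin{proof}
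Divide $J$ into $O(\rho^{-2}+M^{-1}\|\cL k\|_{L^1L^2(\Omega_R)})$ intervals of length at most $\rho^2$ on which $\|\cL k\|_{L^1L^2(\Omega_R)}\le M$. It suffices to bound the $L^3L^6$ norm by $CM$ on each interval and each of the four half-planes that form $\Omega_{R+\rho}$. By translation and scaling, we may assume that the interval has length at most $1$, that $\cL k$ is controlled in $\{x_1>0\}$, and that the norm is taken over $\{x_1>1\}$. Subtract the Duhamel integral of $\one_{x_1>0}\cL k$, which obeys the usual Strichartz estimates, and mollify. We may then assume that $k$ is smooth in $x$ and that $\cL k=0$ for $x_1>\frac18$.

Take a smooth $\zeta(x_1)$, equal to $0$ for $x_1\le\frac14$ and to $1$ for $x_1\ge1$, such that $\beta=\sqrt{\zeta\zeta'}$ is smooth, and positive on $(\frac14,1)$. Let $A=\zeta D_1\la D_1\ra^{-1}\zeta$. Then $\frac d{dt}\la Ak,k\ra=\la i[D_1^2,A]k,k\ra$, and $i[D_1^2,A]-4\beta\la D_1\ra\beta$ is a pseudodifferential operator of order zero in $x_1$. Integrating in time, we get $\|\la D_1\ra^{1/2}\beta k\|_{L^2L^2}\lesssim M$.

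Now let $\zeta_1(x_1)$ be smooth, equal to $0$ for $x_1\le\frac12$ and to $1$ for $x_1\ge\frac34$. Then $\cL(\zeta_1k)=[\partial_1^2,\zeta_1]k$ is supported in a bounded range of $x_1$ and has norm $O(M)$ in $L^2_tH^{-1/2}_{x_1}L^2_{x_2}$. The dual of the one-dimensional local smoothing estimate \cite{KPV}, the Strichartz estimate and the Christ--Kiselev lemma \cite{CK} give $\|\zeta_1k\|_{L^3L^6}\lesssim M$.
\end{proof}

We shall combine this with a standard iteration. If $n(R)$ is bounded and nonnegative, then
\begin{equation}\label{iter}
n(R')\le\frac{A}{(R'-R)^2}+\frac{n(R)}8\quad(R_0\le R<R'\le R_0+1)\qquad\Longrightarrow\qquad n(R_0+1)\le8A,
\end{equation}
as one sees along the radii $R_0+2^{-j}$.

\begin{lem}[Outgoing waves do not return]\label{Ret}
Let $R\ge1$, let $t_1,t_2>0$ with $t_1+t_2\le1$, and let $G$ be supported in $B_{4R}$. Then
\[
\|e^{it_1\Delta}(1-\chi_{100R})e^{it_2\Delta}G\|_{H^2(B_{4R})}\lesssim R^{-4}\|G\|_1.
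\]
\end{lem}

\begin{proof}
Let $t=t_1+t_2$ and $t_3=t_1t_2/t\le t$. Completing the square, we find that the kernel is
\[
(4\pi it)^{-1}e^{i|x-y|^2/4t}\,\big(1-e^{it_3\Delta}\chi_{100R}\big)\Big(\frac{t_2x+t_1y}{t}\Big).
\]
By Taylor's formula in $t_3$, the function $1-e^{it_3\Delta}\chi_{100R}$ and its derivatives are $O((t_3/R^2)^n)$ on $B_{4R}$ for every $n$. This absorbs all the factors $R$ and $t^{-1}$.
\end{proof}

\subsection{Nonlinear estimates}
By Lemma \ref{Str} and a continuity argument, there is $\sigma_0\in(0,\frac12)$ such that every $H^1$ solution satisfies
\begin{equation}\label{small}
\|e^{i(t-t_0)\Delta}u(t_0)\|_{S([t_0,\infty))}\le\sigma_0\quad\Longrightarrow\quad\|u\|_{S([t_0,\infty))}\le2\sigma_0.
\end{equation}
Let $u,\tilde u$ be solutions on $I\ni0$ with $S(I)$ norms at most $M$. Divide $I$ into intervals on which these norms are small, and apply Lemma \ref{Str} with $\frac1{p'}=\frac\alpha q+\frac1p$ on successive unions of them. This gives
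\begin{equation}\label{stab}
\|u-\tilde u\|_{S(I)}\lesssim_M\|u_0-\tilde u_0\|_{\dot H^s},\qquad\|u-\tilde u\|_{L^pY\cap L^\infty L^2}\lesssim_M\|u_0-\tilde u_0\|_2.
\end{equation}
In particular, solutions are unique. The next lemma, a form of Tartar's nonlinear interpolation \cite{Ta}, reduces both theorems to a priori bounds.

\begin{lem}\label{Red}
Let $\mathcal H$ be $\dot H^s$ or $H^s$, and let $I\ni0$ be an interval. Suppose that the $H^1$ solutions with data in any compact subset of $\mathcal H$ are bounded in $S(I)$. Then every $u_0\in\mathcal H$ generates a solution in $L^\infty(I;\dot H^s)\cap S(I)$. It depends continuously on $u_0$ in $C(J;\dot H^s)\cap S(I)$ for compact $J\subset I$. If $I=\R$, it scatters in $\mathcal H$.
\end{lem}

\begin{proof}
Let $u_{(\lambda)}$ be the solution with datum $P_{\le\lambda}u_0$. If $u_0\in H^1$ ranges over a precompact subset of $\mathcal H$, so do all the $P_{\le\lambda}u_0$. By \eqref{stab} and conservation of $E(u_{(\lambda)})$, uniformly on such a set,
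\begin{equation}\label{env}
\lambda^s\|P_{>\lambda}u\|_{L^\infty L^2}\lesssim\lambda^s\|P_{>\lambda}u_0\|_2+\lambda^{s-1}E(P_{\le\lambda}u_0)^{1/2}\lesssim c_\lambda(u_0).
\end{equation}
Take $H^1$ data that converge in $\mathcal H$. The solutions converge in $S(I)$ by \eqref{stab}. Their nonlinearities converge in $L^1(J;Y')$, so each dyadic piece converges in $C(J;L^2)$. By \eqref{env}, the solutions converge in $C(J;\dot H^s)$. This gives existence and continuity, and extends \eqref{env} to all data.

Let $I=\R$. By \eqref{stab}, $F(u)-F(u_{(\lambda)})\in L^{p'}Y'$, so $u-u_{(\lambda)}$ scatters in $L^2$. By \eqref{env}, $u_{(\lambda)}\to0$ in $L^\infty\dot H^s$ as $\lambda\to0$. Hence each dyadic piece of $e^{-it\Delta}u(t)$ converges as $t\to\pm\infty$, and \eqref{env} gives convergence in $\dot H^s$. If $u_0\in L^2$, then \eqref{stab} with $\tilde u=0$ also gives scattering in $L^2$.
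\end{proof}

\begin{lem}[Morawetz inequality]\label{Mor}
Let $R\ge1$ and $|J|\le R^2$. Let $U\in C(J;H^1)$ solve $\cL U=F(U)+f$ with $\|f\|_{L^1H^{1/2}}\le1$. Let $\ell=e^{it\Delta}P\psi$, where $\psi\in H^1$ and $\|\psi\|_{\dot H^s}\le1$. Then
\[
\int_J\int_{B_R}\big(|\nabla U|^2+|x|^{-b}|U|^m\big)\,dx\,dt\lesssim R\big(1+\|U-\ell\|_{L^\infty H^{1/2}}^2\big)+|J|\,\|\psi\|_{\dot H^s}^2.
\]
\end{lem}

\begin{proof}
Let $a=(R^2+|x|^2)^{1/2}$, $A=2\nabla a\cdot\nabla+\Delta a$ and $\mathcal M(U)=\operatorname{Im}\la AU,U\ra$. The virial identity reads
\[
\frac d{dt}\mathcal M(U)=\int\Big(4a_{jk}\partial_jU\partial_k\bar U-\Delta^2a\,|U|^2+\Big(\frac{2\alpha}m\Delta a+\frac{4b}{ma}\Big)|x|^{-b}|U|^m\Big)dx+2\operatorname{Re}\la AU,f\ra.
\]
The first and third terms are nonnegative, and on $B_R$ they control $R^{-1}$ times the integrand in the statement.

Let $h=U-\ell$. The operator $A$ maps $H^{1/2}$ to $H^{-1/2}$ uniformly in $R$, and $\|A\ell\|_2\lesssim1$ by Hardy's inequality. Hence $\mathcal M(U)-\mathcal M(\ell)$ and $\int_J|\la AU,f\ra|$ are $O(1+\|h\|^2_{L^\infty H^{1/2}})$. Since $|\Delta^2a|\lesssim(R+|x|)^{-3}$ and $\|\ell\|_\infty+\|\nabla\ell\|_2\lesssim\|\psi\|_{\dot H^s}$, both $\int|\Delta^2a||U|^2$ and $\frac d{dt}\mathcal M(\ell)$ are $O(R^{-3}\|h\|_2^2+R^{-1}\|\psi\|_{\dot H^s}^2)$. Integrating over $J$ completes the proof.
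\end{proof}

\section{Global well-posedness}\label{GWP}

\subsection{Control of the energy for exponentially long times}
For later use we allow a forcing term. Let $u\in C([0,T_0];H^1)$ solve
\begin{equation}\label{forced}
\cL u=F(u)+f,\qquad f\in L^1H^s.
\end{equation}
For $T\le T_0$, let $u_T\in C(\R;H^1)$ equal $u$ on $[0,T]$ and solve the free equation outside $[0,T]$.

\begin{prop}\label{Long}
There are $C_0\ge1$, $\eta_0>0$ and $\tau_*\in\{4^{-1},4^{-2},\dots\}$ with the following property. Let $0<\epsilon\le\eta_0$ and
\begin{equation}\label{hyp}
K(u_0)\le\epsilon^2,\qquad\|c_1(f)\|_{L^1_t}\le\epsilon,\qquad\|P_{>1}u_0\|_{\dot H^s}+\|f\|_{L^1\dot H^s}\le\eta_0.
\end{equation}
Assume one of the following:
\begin{itemize}
\item[(i)] $T_0\le\exp(\epsilon^{-2-\delta})$;
\item[(ii)] $\|Q_{>\tau_*}u_T\|_{L^2Y}\le1$ for all $T\le T_0$.
\end{itemize}
Then, for all $T\le T_0$, the functions $w=Qu_T$ and $v=u_T-w$ satisfy
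\begin{equation}\label{boot}
\sup_{[0,T]}\big(K(u)+\|w\|_Y^m\big)+\|v\|_X^2\le(C_0\epsilon)^2,\qquad\|v\|_{S(\R)}\le C_0\eta_0.
\end{equation}
\end{prop}

\begin{proof}
Write $\be=C_0\epsilon$ and $\bn=C_0\eta_0$. We choose $\tau_*$ first, then $C_0$, and finally $\eta_0$, so that $\bn$ is as small as we wish. Implicit constants do not depend on $C_0$. Fix a power $\mu$ of $4$ with $\mu\ge4m$.

By Lemmas \ref{Str} and \ref{Smo}, the left sides of \eqref{boot} are continuous in $T$, and the bounds hold strictly at $T=0$. It therefore suffices to assume \eqref{boot} for all times up to $T$ and to improve it. Let $I=[0,T]$, write $u$ for $u_T$ and $f$ for $\one_If$, and set
\[
G=\one_IF(u),\qquad W=\one_Iw.
\]
Then $\cL u=G+f$ and $\|\min(1,|\xi|)\hat u(t)\|_2\le\be$ on all of $\R$.

\medskip\noindent\textit{Step 1. Basic bounds.}
On $I$ we have $\|w\|_Y^\alpha\le\be^{2\alpha/m}\le\be$. Also $\|v\|_{L^rY}\le\bn$ for $2\le r\le q$. H\"older's inequality gives
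\begin{equation}\label{b1}
\|G-F(W)\|_{X'}+\int_\R\|v\|_Y^{\alpha+1}dt\lesssim\bn\be,\qquad\sup_t\int_t^{t+1}\|G\|_{Y'}\lesssim\be,
\end{equation}
where the first integral is bounded by $\|v\|_{L^2Y}\|v\|^\alpha_{L^{2\alpha}Y}$. In particular $\|QG\|_{L^\infty Y'}\lesssim\be$.

Bernstein's inequality in time gives $\|P_{>1}w_t\|_{L^\infty L^2}\lesssim\be$. The equation $\Delta w=-iw_t+QG+Qf$ then bounds $P_{>1}w$, and hence $P_{>1}w_t$, by $C\be$ in $L^\infty H^{2-\theta}$. This space embeds in $L^\infty(Y\cap L^\infty)$. The equation for $u$ gives $\int_t^{t+1}\|Pu_t\|_{\dot H^\theta}\lesssim\be$. Consequently
\begin{equation}\label{b2}
\|w_t\|_{L^\infty Y}+\|w-Pu\|_{L^\infty Y}\lesssim\be,\qquad\|w(t)\|_Y\lesssim\be^{2/m}\la\operatorname{dist}(t,I)\ra.
\end{equation}
By Cauchy--Schwarz in frequency, $|Pw(t,x)-Pw(t,y)|\lesssim\be\log^{1/2}(2+|x-y|)$. Averaging over $y\in B_1$, we obtain
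\begin{equation}\label{b3}
|W(t,x)|\lesssim\be^{2/m}\la x\ra^{\delta/\alpha}.
\end{equation}

\medskip\noindent\textit{Step 2. A bound independent of $T$.}
We claim that
\begin{equation}\label{crude}
\|Q_{>\tau_*}u\|_{L^2Y}\le\be^{-C_1},
\end{equation}
with $C_1$ independent of $\tau_*$. Only case (i) needs proof. We shall show that $W$ is analytic in time, up to an error that is square integrable in time.

Choose a dyadic $\lambda_0\sim\be^{1+\delta}$ and put $\tau_0=\lambda_0^2$ and $\tau_1=\tau_0/\mu$. We may assume $2\tau_0\le\tau_*$. Write $O_*$ for any function whose $L^2(\R;Y)$ norm is at most $C\be^{-C}$, with $C=C(b,\alpha)$. For $\tau_1\le\tau\le1$ we have
\begin{equation}\label{out}
[\one_I,Q_{\le\tau}]w=O_*,\qquad\one_{I^c}Q_{>\tau}u=O_*.
\end{equation}
The first follows from Lemma \ref{Cut} and \eqref{b2}. For the second, on $J=(T,\infty)$, write $u=u^++k$ with $u^+=e^{i(t-T)\Delta}u(T)$. Then $Q_{>\tau}u^+=O_*$ by \eqref{sm2}. The function $k$ vanishes on $J$, so $\one_JQ_{>\tau}k=-[\one_J,Q_{\le\tau}]k$. Lemma \ref{Cut} applies, because $w$ and $Pu^+$ are $O(\la t-T\ra)$ in $Y$, while $v$ and $P_{>1}u^+$ are bounded in $L^2Y$. The half-line $t<0$ is treated in the same way.

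Since $v=O_*$, it follows from \eqref{out} that
\[
W=W_1+\sum_{\tau_1<\tau\le1}Q_\tau u+O_*,\qquad W_1=Q_{\le\tau_1}W.
\]
Apply \eqref{ell} to each term. By \eqref{sym}, $\|\cE_\tau(t)\phi\|_{\dot H^\theta}\lesssim\la\tau t\ra^{-2}c_1(\phi)$, so $\cE_\tau f=O_*$. For $\tau>\tau_0$ we also use the two Duhamel formulas
\[
u=e^{it\Delta}u_0+\cD_{-\infty}(G+f)=u^++\cD_{+\infty}(G+f)
\]
to evaluate $\Pi_{\nu,\tau}u$, the first on $x\cdot\nu<0$ and the second on $x\cdot\nu\ge0$. The free waves and $f$ contribute $O_*$, by \eqref{sm2} and Minkowski's inequality. Hence $Q_\tau u=\cT_\tau G+O_*$. By \eqref{sm1}, \eqref{b1} and Bernstein's inequality in time, we may replace $G$ by $F(W)$ here. Thus
\begin{equation}\label{Weq}
W=W_1+W_2+\cT F(W)+r,\qquad r=O_*,
\end{equation}
where
\[
\cT=\sum_{\tau_0<\tau\le1}\cT_\tau,\qquad W_2=\sum_{\tau_1<\tau\le\tau_0}\big(\cE_\tau QG+Q_\tau\Pi_\tau u\big).
\]

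Let $\|\phi\|_Z=\|\phi\|_\infty+\lambda_0\|\phi\|_2$. Splitting at $|x|=1/\lambda_0$ gives
\begin{equation}\label{Z}
\|\la x\ra^{-\delta}\phi\|_2\lesssim\lambda_0^{\delta-1}\|\phi\|_Z,\qquad\|\phi\|_Y\lesssim\lambda_0^{-\gamma}\|\phi\|_Z.
\end{equation}
By \eqref{sym}, the bound on $QG$ in $\dot H^{-\theta}$ and Bernstein's inequality,
\[
\|W_2\|_{L^\infty Z}\lesssim\lambda_0^{-\gamma}\be\lesssim\be^{2/m}.
\]
The function $W_1$ obeys the bound \eqref{b3}. Both $W_1$ and $W_2$ have time frequencies in $[-2\tau_0,2\tau_0]$. They therefore extend holomorphically to $\Sigma=\{|\operatorname{Im}t|<1/\tau_0\}$ with the same bounds, up to constants. Since $\alpha$ is even, we may let $F$ act on holomorphic functions by replacing $\overline{a(t)}$ with $\overline{a(\bar t)}$.

For bounded holomorphic $a:\Sigma\to Z$, consider
\[
\Phi(a)=\cT\big[F(W_1+W_2+a)-F(W_1)\big].
\]
If $a,a'$ have norm $O(\be^{2/m})$ in $L^\infty(\Sigma;Z)$, then \eqref{b3}, \eqref{Z} and $1-b+2\delta\le-\delta$ give
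\[
\sup_\Sigma\|F(W_1+a)-F(W_1+a')\|_V\lesssim\be\lambda_0^{\delta-1}\sup_\Sigma\|a-a'\|_Z,\qquad\be\lambda_0^{\delta-1}\sim\be^{\delta^2}.
\]
By Lemma \ref{Enss}, $\cT$ is a convolution in time whose kernel has $L^1$ norm $O(\log^2\be)$ as a map from $V$ to $Z$. It preserves holomorphy. Hence $\Phi$ is a contraction of the ball of radius $\be^{2/m}$. Let $a$ be its fixed point, the limit of $a_0=0$, $a_{n+1}=\Phi(a_n)$.

We now compare $W$ with $W_1+W_2+a$ for real $t$. The function $F(W_1)$ has time frequencies in $[-\tau_0/2,\tau_0/2]$, so $\cT F(W_1)=0$. By \eqref{Weq}, the errors $r_n=W-W_1-W_2-a_n$ belong to $L^2Y$ for $n=0$ and satisfy
\[
r_{n+1}=\cT[F(W)-F(W-r_n)]+r.
\]
By \eqref{sm1} and \eqref{Z},
\[
\|r_{n+1}\|_{L^2Y}\le C\lambda_0^{-2\gamma}\big(\lambda_0^{-\gamma}\be^{2/m}\big)^\alpha\|r_n\|_{L^2Y}+\|r\|_{L^2Y}.
\]
The coefficient is at most $C\lambda_0^{b-2}\be\le\frac12$. Fatou's lemma gives $W=W_1+W_2+a+O_*$.

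Since $Q_{>\tau_*}$ annihilates $W_1$ and $W_2$, this and \eqref{out} yield $Q_{>\tau_*}u=\one_IQ_{>\tau_*}a+O_*$. Shifting the contour in $\Sigma$, separately for positive and negative frequencies, gives $\|Q_\tau a\|_{L^\infty Z}\lesssim e^{-c\tau/\tau_0}$ for $\tau\ge\tau_0$. Therefore
\[
\|\one_IQ_{>\tau_*}a\|_{L^2Y}\lesssim T^{1/2}\lambda_0^{-\gamma}e^{-c\tau_*/\tau_0}.
\]
As $\tau_0\sim(C_0\epsilon)^{2+2\delta}$, assumption (i) makes this at most $1$ when $\eta_0$ is small. This proves \eqref{crude}.

\medskip\noindent\textit{Step 3. The high frequencies.}
Fix an integer $n_*\ge C_1+2$ and take $\tau_*=\mu^{-n_*}$. Let $x_n=\|Q_{>\mu^{-n}}u\|_{L^2Y}$. For $0\le n<n_*$, put $\tau=\mu^{-n}$ and $w'=Q_{\le\tau/\mu}w$, and write
\begin{equation}\label{three}
G=(G-F(W))+\one_I(F(w)-F(w'))+\one_IF(w').
\end{equation}
We have $\|w-w'\|_{L^2Y}\lesssim x_{n+1}$, and $w'$ obeys the second bound of \eqref{b2} with a constant depending on $n$. The function $F(w')$ has time frequencies in $[-\tau/2,\tau/2]$. By \eqref{b1} and Lemma \ref{Cut},
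\[
\|Q_{>\tau}G\|_{X'}\lesssim\bn\be+\be x_{n+1}+\be^{3/2}.
\]
Now \eqref{sm3} gives $x_n\lesssim\be(1+x_{n+1})$. Starting from \eqref{crude}, we obtain $x_1\lesssim\be$. Taking $n=0$, we conclude that $\|Q_{>1}G\|_{X'}\lesssim\bn^{1/2}\be$. Therefore
\begin{equation}\label{hi}
\|v\|_X+\|P_{>1}u(T)\|_2\lesssim\epsilon+\bn^{1/2}\be.
\end{equation}
For the second term we used Duhamel's formula, duality and the identity
\[
\int\la G,e^{it\Delta}P_{>1}\phi\ra\,dt=\int\la Q_{>1}G,Q_{>1/2}e^{it\Delta}\phi\ra\,dt.
\]
After applying $Q_{>1}$, the three terms of \eqref{three} with $n=0$ are $O(\bn^2)$, $O(\be^2)$ and $O(\be^{3/2})$ in $L^{q/(\alpha+1)}Y'$. Here we used $2\le q/(\alpha+1)\le q$ and, for the middle term, Bernstein's inequality in time. Lemma \ref{Str} gives
\begin{equation}\label{hiS}
\|v\|_S\lesssim\eta_0+\bn^{3/2}.
\end{equation}

\medskip\noindent\textit{Step 4. The energy.}
Let $\tilde w=Q^{1/2}u$. Then $\frac d{dt}\frac12\|\nabla\tilde w\|_2^2=-\operatorname{Re}\la Q^{1/2}(G+f),\tilde w_t\ra$. As $t\to\pm\infty$, we have $\tilde w-P^{1/2}u\to0$ in $H^1$. Integrating over $\R$ and adding the potential energy, we find
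\begin{equation}\label{en}
\Big[\tfrac12\|\nabla P^{1/2}u\|_2^2+\tfrac1m\|w\|_Y^m\Big]_0^T=-\operatorname{Re}\int_I\la F(u)-F(w)+f,w_t\ra\,dt.
\end{equation}
The term $P_{>1}f$ contributes $O(\epsilon\be)$. For $Pf$, substitute $w_t=i\Delta w-iQG-iQf$. The first two terms contribute $O(\epsilon\be)$. The third contributes nothing, since $PQ$ is self-adjoint.

Next, write $F(u)-F(w)=F'(w)v+\mathcal R$, where $\|\mathcal R\|_{Y'}\lesssim\|v\|_Y^2+\|v\|_Y^{\alpha+1}$ on $I$. By \eqref{b1} and \eqref{b2}, $\mathcal R$ contributes $O(\bn\be^2)$. The real linear map $F'(w)$ is symmetric and $v=Q_{>1/2}v$, so the remaining term is at most
\[
\|v\|_{L^2Y}\,\big\|Q_{>1/2}\big(\one_IF'(w)w_t\big)\big\|_{L^2Y'}.
\]
Replacing $w$ by $w'=Q_{\le1/\mu}w$ changes the last norm by $O(\be x_1)=O(\be^2)$. The function $F'(w')w'_t$ has time frequencies in $[-\frac12,\frac12]$, so Lemma \ref{Cut} and \eqref{b2} bound its contribution by $C\be^2$. Thus the right side of \eqref{en} is $O(\epsilon\be+\bn\be^2)$.

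By \eqref{b2}, $w$ and $Pu$ differ by $O(\be)$ in $Y$. Combining this with \eqref{hi} and \eqref{en}, we get
\[
K(u(T))\lesssim\epsilon^2+\epsilon\be+\bn\be^2.
\]
The same argument applies to every smaller value of $T$, and \eqref{b2} then gives the same bound for $\sup_I\|w\|_Y^m$. For $C_0$ large and $\eta_0$ small, these bounds together with \eqref{hi} and \eqref{hiS} improve \eqref{boot} by a factor $\frac12$.
\end{proof}

\subsection{Choice of the truncation frequency}

\begin{prop}\label{Box}
There is $\eta_1>0$ such that the following holds for every $\kappa\in(0,1)$ and all $E_0$ sufficiently large in terms of $\kappa$. Let $u\in C(I;H^1)$ solve \eqref{forced} on $I=[t_0,t_1]$, with $|I|\le1$ and
\[
u(t_0)=\phi+\psi,\qquad E(\phi)\le E_0,\qquad\|\psi\|_{\dot H^s}+\|f\|_{L^1\dot H^s}\le\eta_1.
\]
Then $\|u\|_{S(I)}\le C(E_0)$ and, for dyadic $\lambda\ge2$,
\begin{equation}\label{box}
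\|P_\lambda u\|_{L^\infty(I;L^2)}\lesssim\lambda^{-1}E_0^{(1+\kappa)/2}+\lambda^{-s}\beta_\lambda,\qquad\sum_\lambda\beta_\lambda^2\le1.
\end{equation}
\end{prop}

\begin{proof}
Take $t_0=0$. By $\dot H^\theta\subset Y$, we have $K(\phi+\psi)\lesssim E(\phi)+c_1(\psi)^2$ whenever the right side is at most $1$. For a large constant $C$ and dyadic $\Lambda$ with $\Lambda^{2-2s}\ge E_0^{1+\kappa/2}$, let
\[
\epsilon_\Lambda=C\big(\Lambda^{s-1}E_0^{1/2}+c_\Lambda(\psi)+\|c_\Lambda(f)\|_{L^1_t}\big).
\]
Minkowski's inequality gives $\sum_\Lambda\epsilon_\Lambda^2\lesssim E_0^{-\kappa/2}+\eta_1^2$. If $\eta_1$ is small and $E_0$ is large, each $u^\Lambda$ satisfies \eqref{hyp} with $\epsilon=\epsilon_\Lambda\le\eta_0$, on an interval of length at most $\Lambda^2$.

By the pigeonhole principle there is $\Lambda_0$ with
\[
E_0^{1+\kappa/2}\le\Lambda_0^{2-2s}\le E_0^{1+\kappa},\qquad\epsilon_{\Lambda_0}^2\lesssim(\kappa\log E_0)^{-1}.
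\]
For large $E_0$ we have $\log\Lambda_0^2\le\epsilon_{\Lambda_0}^{-2-\delta}$, so case (i) of Proposition \ref{Long} applies to $u^{\Lambda_0}$. In particular, $\|u\|_{S(I)}\le\Lambda_0^{2/q}+1$.

Let $\Lambda_j=\tau_*^{-j/2}\Lambda_0$. After rescaling, the bound on $\|v\|_X$ for $u^{\Lambda_j}$ gives hypothesis (ii) for $u^{\Lambda_{j+1}}$, because $C_0\eta_0$ is small in terms of $\tau_*$. By induction, $\sup_tK(u^{\Lambda_j})\lesssim\epsilon_{\Lambda_j}^2$ for all $j$. The case $j=0$ gives \eqref{box} for $\lambda\le\Lambda_0$. For $\Lambda_j\le\lambda<\Lambda_{j+1}$ we get $\|P_\lambda u\|_{L^\infty L^2}\lesssim\lambda^{-s}\epsilon_{\Lambda_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (a)]
Cover a compact subset of $\dot H^s$ by finitely many balls of radius $\eta_1$ with centers in $C_c^\infty$. After rescaling $[0,T]$ to $[0,1]$, Proposition \ref{Box} bounds the corresponding $H^1$ solutions in $S([0,T])$. Negative times follow by time reversal. Lemma \ref{Red} completes the proof.
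\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} (b)]
Consider $H^1$ solutions with data in a compact subset of $H^s$, on which the constants may now depend. Let $T$ be large. After the same rescaling we have $E_0=CT^{1-s}$, and the $L^2$ norm is $O(T^{-s/2})$. Use mass conservation for $\lambda\le\sqrt T$ and \eqref{box} for larger $\lambda$. In the original variables, this gives $\|u(t)\|_{H^s}\lesssim T^\kappa$ on $[0,T]$.

Apply Lemma \ref{Mor} with $\psi=0$ and $R=\sqrt T$. Outside $B_R$ use $H^s\subset L^m$, which holds since $s>1-\frac2m$. We obtain
\[
\int_0^T\|u\|_Y^m\,dt\lesssim T^{\frac12+2\kappa}+T^{1-\frac b2+m\kappa}\lesssim T^{\frac12+m\kappa}.
\]
Since $\frac1q+\gamma=\frac{m-1}m(1-s)$, H\"older's inequality gives
\[
T^{1/q-\theta}\|F(u)\|_{L^1([0,T];Y')}\lesssim T^{\frac{m-1}m(\frac12-s+m\kappa)}.
\]
For small $\kappa$ this tends to $0$ as $T\to\infty$. So does $\|e^{it\Delta}u_0\|_{S([T/2,\infty))}$, uniformly on the compact set. By \eqref{past} and \eqref{small}, $\|u\|_{S([T,\infty))}\le1$ for some uniform $T$. The interval $[0,T]$ was treated in part (a), and Lemma \ref{Red} applies with $\mathcal H=H^s$ and $I=\R$.
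\end{proof}

\section{Scattering for the cubic equation}\label{Scat}

In this section $\alpha=2$, so that $s=b/2$. Theorem \ref{T1} will follow from the next statement, in which the critical norm of $\phi_0$ is unrestricted.

\begin{prop}\label{Main}
There is $\eta>0$ such that every $H^1$ solution with
\[
u_0=\phi_0+\psi_0,\qquad\phi_0\in C_c^\infty(B_1),\qquad\|\phi_0\|_2+\|\psi_0\|_{\dot H^s}\le\eta
\]
satisfies $\|u\|_{S([1,\infty))}\le1$.
\end{prop}

Fix such a solution and set $\ell=e^{it\Delta}P\psi_0$ and $h=u-\ell$. Then
\[
\|h(0)\|_2+\|\ell\|_{W^{1,\infty}}+\|\nabla\ell\|_2\lesssim\eta.
\]
On intervals $J\subset[0,1]$ we use the norms
\[
\|k\|_{\cX}=\|k\|_{L^\infty L^2}+\|k\|_{L^3L^6(B_3^c)},\qquad\|k\|_{\cB}^2=\sum_{\lambda\ge1}\lambda^{2s}\|P_\lambda k\|_{L^\infty L^2}^2.
\]

\subsection{The solution away from the origin}

\begin{lem}\label{Mass}
If $\eta$ is small, then $\|h\|_{\cX([0,1])}\lesssim\eta$.
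\end{lem}

\begin{proof}
Work on $[0,t]\subset[0,1]$. Let $M=\|h\|_{L^\infty L^2}$ and $n(R)=\|h\|^3_{L^3L^6(\Omega_R)}$, which is finite since $h\in C_tH^1$. As $|x|^{-b}\in L^2(\Omega_1)$, we have $\|F(u)\|_{L^1L^2(\Omega_R)}\lesssim n(R)+\eta^3$ for $R\ge1$. Lemma \ref{Ext} gives
\[
n(R')\lesssim(R'-R)^{-2}M^3+M^2(n(R)+\eta^3),\qquad1\le R<R'\le2.
\]
As long as $M$ is small, \eqref{iter} yields $n(2)\lesssim M^3+\eta^3$. Note that $B_3^c\subset\Omega_2$.

The masses of $u$ and $\ell$ are conserved, so $\|h\|_2^2+2\operatorname{Re}\la h,\ell\ra$ is constant. We have $|\la h,\chi_3\ell\ra|\lesssim\eta M$ and
\[
\frac d{dt}\operatorname{Re}\la h,(1-\chi_3)\ell\ra=\operatorname{Im}\la h,[\Delta,\chi_3]\ell\ra+\operatorname{Im}\int(1-\chi_3)|x|^{-b}|u|^2h\bar\ell\,dx.
\]
The right side is $O(\eta M+\eta\|h\|_{L^3(\Omega_2)}^3)$. Hence $M^2\lesssim\eta^2+\eta M+\eta(M^3+\eta^3)$, and a continuity argument in $t$ gives $M\lesssim\eta$.
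\end{proof}

It follows that, on $[0,1]$ and for $\rho\ge3$,
\begin{equation}\label{far}
\|(1-\chi_\rho)(F(u)-F(\ell))\|_{L^1L^2}\lesssim\rho^{-b}\eta^3,\qquad\|(1-\chi_\rho)F(\ell)\|_{L^1H^1}\lesssim\eta^3.
\end{equation}
We also record a qualitative fact. The function $(1-\chi_\rho)F(u)$ has norm at most $C(u)\rho^{-b}$ in $L^\infty W^{1,4/3}$. By Strichartz estimates, its Duhamel integrals obey the same bound in $C_tH^1$.

\begin{lem}[Decomposition into small and outgoing waves]\label{Dec}
For each $t_0\in[0,1]$ there are free waves $\Psi$ and $z_\lambda$ in $H^1$ such that
\[
e^{i(t-t_0)\Delta}u(t_0)=\Psi+\sum_{\lambda\ge1}z_\lambda,\qquad\|\Psi\|_{\dot H^s}^2+\sum_\lambda\|z_\lambda\|_2^2\lesssim\eta^2.
\]
Each $z_\lambda$ has frequencies in the support of $P_\lambda$. If $\lambda\ge2$ and $t-t_0\ge48\lambda^{-1/4}$, then
\begin{equation}\label{gone}
\|z_\lambda(t)\|_{H^2(B_{\lambda(t-t_0)/4})}\lesssim\frac\eta{\lambda^2(t-t_0)}.
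\end{equation}
\end{lem}

\begin{proof}
For each $\lambda$ let $\rho=3\lambda^{3/4}$, and write $u=e^{it\Delta}\psi_0+g_\lambda+k_\lambda$, where
\[
g_\lambda=\cD_0\big((1-\chi_\rho)F(u)\big),\qquad k_\lambda=e^{it\Delta}\phi_0+\cD_0\big(\chi_\rho F(u)\big).
\]
By \eqref{far}, we have $\|g_\lambda\|_2\lesssim\eta^3$ and $\lambda^s\|P_\lambda g_\lambda\|_2\lesssim\eta^3(\lambda^{-b/4}+\lambda^{s-1})$ on $[0,1]$. Lemma \ref{Mass} then gives $\|k_\lambda\|_2\lesssim\eta$ and $\sum_\lambda\|P_\lambda k_\lambda\|_2^2\lesssim\eta^2$. Define the free waves by
\[
\Psi(t_0)=e^{it_0\Delta}\psi_0+\sum_\lambda P_\lambda g_\lambda(t_0),\qquad z_\lambda(t_0)=P_\lambda k_\lambda(t_0).
\]
Only \eqref{gone} remains to be proved. We have
\[
k_\lambda=\chi_{2\rho}k_\lambda-\cD_0\big([\Delta,\chi_{2\rho}]k_\lambda\big).
\]
Thus $z_\lambda$ is a superposition of waves emitted at times $t'\in[0,t_0]$ from $B_{4\rho}$, by sources of size $O(\eta)$ in $H^{-1}$. For $y\in B_{4\rho}$ and $x$ in the ball of \eqref{gone}, we have $|x-y|\le\lambda(t-t')/2$, while the group speed is at least $\lambda$. The derivatives of order $j$ of the kernel of $P_\lambda e^{i(t-t')\Delta}$ are therefore $O(\lambda^{2+j}(\lambda^2(t-t'))^{-n})$ there, for every $n$. Since $\lambda\le\lambda^2(t-t_0)$, this proves \eqref{gone}.
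\end{proof}

\begin{lem}\label{Tail}
Let $J\subset[0,1]$, and let $\zeta$ be either $1$ or $\chi_R$ with $R\ge1$. Suppose that $U\in C(J;H^1)$ solves $\cL U=\zeta F(U)+f$ and that, for some $A\ge1$,
\[
\|f\|_{L^1H^s}+\|U-\ell\|_{\cX}\lesssim1,\qquad\|U-\ell\|_{\cB}\le A.
\]
Then $\|(1-\chi_\rho)F(U)\|_{L^1H^s}\lesssim\rho^{1-b}+\rho^{-b}A$ for $\rho\ge10$.
\end{lem}

\begin{proof}
The $L^1L^2$ norm is $O(\rho^{1-b})$, so it suffices to estimate the differences $d_yk=k(\cdot+y)-k$ in $L^2_y=L^2(B_1,|y|^{-2-2s}dy)$. The quantity
\[
M_y=\|d_yU\|_{L^\infty L^2}+\|d_yf\|_{L^1L^2}+|y|
\]
has norm $O(A)$ in $L^2_y$, by $\|d_yP_\lambda k\|_2\lesssim\min(1,\lambda|y|)\|P_\lambda k\|_2$ and Schur's test. For $|x|>4$,
\begin{equation}\label{diff}
|d_y(\zeta F(U))|\lesssim|x|^{-b}\big((|U|^2+|U(\cdot+y)|^2)|d_yU|+|y||U|^3\big).
\end{equation}
Hence $\|\cL d_yU\|_{L^1L^2(\Omega_r)}\lesssim M_y+\|d_yU\|_{L^3L^6(\Omega_r)}$ for $4\le r\le5$. Lemma \ref{Ext}, Young's inequality and \eqref{iter} give $\|d_yU\|_{L^3L^6(\Omega_5)}\lesssim M_y$.

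Inequality \eqref{diff} also holds with $1-\chi_\rho$ in place of $\zeta$. With $n(t)=1+\|U-\ell\|_{L^6(B_3^c)}$, it gives
\[
\|d_y((1-\chi_\rho)F(U))\|_2\lesssim\rho^{-b}\big(\|d_yU\|_2+n^2\|d_yU\|_{L^6(\Omega_5)}\big)+|y|\rho^{1-b}n^3.
\]
Take the $L^2_y$ norm and integrate in time. We conclude by $\|n\|_{L^3_t}\lesssim1$ and Minkowski's inequality $\|\cdot\|_{L^3_tL^2_y}\le\|\cdot\|_{L^2_yL^3_t}$.
\end{proof}

\subsection{Shrinking the nonlinear region}
We say that $\mathbf H(R,t_0)$ holds if, on the time interval $[t_0,1]$,
\begin{gather}
\|(1-\chi_R)F(u)\|_{L^1H^s}\le R^{-\delta},\label{H1}\\
\|\cD_{t_0}F(u)\|_{\cB}\le R^{b-2\delta},\label{H2}\\
\int_{t_0}^1\int_{B_{200R}}\big(|\nabla u|^2+|x|^{-b}|u|^4\big)\,dx\,dt\le R^3.\label{H3}
\end{gather}

\begin{lem}\label{Step}
There are $\eta_2>0$ and $R_0$, depending only on $b$, such that for $\eta\le\eta_2$, $R\ge R_0$ and $t_0\le\frac14$, property $\mathbf H(R,t_0)$ implies $\mathbf H(R^{7/8},t_1)$ for some $t_1\in[t_0,t_0+R^{-\delta}]$.
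\end{lem}

\begin{proof}
\textit{Step 1. Removal of the outgoing wave.}
By \eqref{H3}, there is $t_1\in[t_0+\frac12R^{-\delta},t_0+R^{-\delta}]$ at which the inner integral in \eqref{H3} is at most $2R^{3+\delta}$. Apply Lemma \ref{Dec} at time $t_0$. Let $z_{\rm lo}$ and $z_{\rm hi}$ be the sums of $z_\lambda(t_1)$ over $\lambda\le R^{5/4}$ and $\lambda>R^{5/4}$, respectively. Then
\[
u(t_1)=\Psi_1+z_{\rm lo}+z_{\rm hi}+g,\qquad g=\cD_{t_0}(\chi_RF(u))(t_1),
\]
where $\Psi_1=\Psi(t_1)+\cD_{t_0}((1-\chi_R)F(u))(t_1)\in H^1$. By \eqref{H1} and Lemma \ref{Mass}, we have $\|\Psi_1\|_{\dot H^s}\lesssim\eta+R^{-\delta}$ and $\|g\|_2\lesssim1$. From now on all norms are taken over $[t_1,1]$. Define
\[
z(t)=e^{i(t-t_1)\Delta}(1-\chi_{100R})(z_{\rm hi}+g),\qquad U=u-(1-\chi_{2R})z.
\]

We claim that $\|z\|_{L^\infty H^2(B_{4R})}\lesssim R^{-1}$. For the part coming from $g$, use Lemma \ref{Ret} and the bound $\|\chi_RF(u)\|_{L^1([t_0,1];L^1)}\lesssim R^3$, which follows from \eqref{H3}. For the other part, \eqref{gone} shows that $e^{i(t-t_1)\Delta}z_{\rm hi}$ is $O(R^{-1})$ in $H^2(B_{200R})$ for all $t\ge t_1$. In particular $\chi_{100R}z_{\rm hi}$ is $O(R^{-1})$ in $H^2$. The claim follows.

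We have $U\in C_tH^1$, $U=u$ on $B_{2R}$, and $\|U-\ell\|_{\cX}\lesssim1$. Moreover,
\begin{equation}\label{Ueq}
\cL U=F(u)+[\Delta,\chi_{2R}]z=\chi_RF(U)+f_1,
\end{equation}
where the commutator term is $O(R^{-1})$ in $L^1H^1$, and $\|f_1\|_{L^1H^s}\lesssim R^{-\delta}$ by \eqref{H1}.

\medskip\noindent\textit{Step 2. Restarting the energy estimate.}
We have $U(t_1)=\phi+\psi$ with
\[
\phi=\chi_{100R}u(t_1)+(1-\chi_{100R})z_{\rm lo},\qquad\psi=(1-\chi_{100R})\Psi_1.
\]
Multiplication by $\chi_{100R}$ is bounded on $\dot H^s$ uniformly in $R$, so $\|\psi\|_{\dot H^s}\lesssim\eta+R^{-\delta}$. Bernstein's inequality gives $\|z_{\rm lo}\|_{H^1}^2+\|z_{\rm lo}\|_4^4\lesssim R^{5/2}$, and Lemma \ref{Mass} gives $\|u\nabla\chi_{100R}\|_2\lesssim1$. By the choice of $t_1$,
\[
E(\phi)\lesssim R^{3+\delta}.
\]
Splitting at frequency $R^{(3+\delta)/2}$, we get $\|(U-\ell)(t_1)\|_{H^s}\lesssim R^{(3+\delta)b/4}\le R^{b-2\delta}$. Together with \eqref{H2} and \eqref{Ueq}, this gives the preliminary bound $\|U-\ell\|_{\cB}\lesssim R^{b-2\delta}$. Lemma \ref{Tail} with $\rho=R$ now shows that
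\[
\cL U=F(U)+f,\qquad\|f\|_{L^1H^s}=\|f_1-(1-\chi_R)F(U)\|_{L^1H^s}\lesssim R^{-\delta}.
\]
Thus Proposition \ref{Box} applies to $U$, with $\kappa=\delta$ and $E_0=CR^{3+\delta}$. Use \eqref{box} for $\lambda\ge E_0^{(1+\delta)/2}$, and the $L^2$ bound on $U-\ell$ for smaller $\lambda$. We obtain the improvement
\begin{equation}\label{gain}
\|U-\ell\|_{\cB}\lesssim A:=R^{(3+5\delta)b/4}.
\end{equation}

\medskip\noindent\textit{Step 3. Conclusion.}
Let $R_1=R^{7/8}$. Since $\delta<\frac1{100}$, we have $A=o(R_1^{b-2\delta})$ as $R\to\infty$. By \eqref{Ueq} and \eqref{gain}, $\|\cD_{t_1}F(u)\|_{\cB}\lesssim A$, which gives \eqref{H2} for $(R_1,t_1)$. Next,
\[
(1-\chi_{R_1})F(u)=(1-\chi_R)F(u)+\chi_R(1-\chi_{R_1})F(U).
\]
By Lemma \ref{Tail}, the $L^1H^s$ norm of this function is at most $R^{-\delta}+C(R_1^{1-b}+R_1^{-b}A)\le R_1^{-\delta}$, which is \eqref{H1}.

Finally, interpolation between $L^2$ and $H^s$ gives $\|U-\ell\|_{L^\infty H^{1/2}}^2\lesssim A^{2/b}=o(R_1^2)$. Since $U=u$ on $B_{200R_1}$, Lemma \ref{Mor} with radius $200R_1$ gives \eqref{H3}.
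\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{Main}]
Fix a large $R_*\ge R_0$, independent of $u$ and $\eta$, such that $\sum_{j\ge1}R_*^{-\delta(8/7)^j}\le\frac14$. Since $u\in C([0,1];H^1)$, Lemma \ref{Tail} with $U=u$ shows that $\mathbf H(R,0)$ holds for all $R$ large enough in terms of $u$. Take $R=R_*^{(8/7)^n}$ with $n$ large, and apply Lemma \ref{Step} $n$ times. We obtain $\mathbf H(R_*,t_*)$ for some $t_*\le\frac14$.

For $t_0\in[\frac12,1]$ and $t\ge t_0$, Duhamel's formula gives
\begin{align*}
e^{i(t-t_0)\Delta}u(t_0)&=e^{i(t-t_*)\Delta}u(t_*)+\cD\big(\one_{[t_*,t_0]}(1-\chi_{R_*})F(u)\big)+\cD\big(\one_{[t_*,t_0]}\chi_{R_*}F(u)\big)\\
&=:\mathbf I+\mathbf{II}+\mathbf{III}.
\end{align*}
We estimate each term in $S([t_0,\infty))$.

For $\mathbf I$, use Lemma \ref{Dec} at time $t_*$, and note that $t-t_*\ge\frac14$. Strichartz and Bernstein estimates give $\|z_\lambda\|_{L^qL^4}\lesssim\lambda^{b/4}\|z_\lambda\|_2$. Outside the ball of \eqref{gone} we have $|x|^{-b/4}\lesssim\lambda^{-b/4}$, and inside it we use \eqref{gone}. Hence
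\[
\|z_\lambda\|_{S([1/2,\infty))}\lesssim\|z_\lambda\|_2+\eta\lambda^{-2}.
\]
For the boundedly many $\lambda$ not covered by \eqref{gone}, this follows from Lemma \ref{Str}. Since $|x|^{-b}$ is a Muckenhoupt $A_4$ weight, the weighted Littlewood--Paley inequality \cite{Ku} gives $\|\sum z_\lambda\|_Y^2\lesssim\sum\|z_\lambda\|_Y^2$. Thus $\mathbf I$ has norm $O(\eta)$.

By \eqref{H1} and Lemma \ref{Str}, $\mathbf{II}$ has norm $O(R_*^{-\delta})$.

For $\mathbf{III}$, let $k=\chi_{2R_*}u$ on $[t_*,1]$. Lemma \ref{Mass} and \eqref{H3} give
\[
\|k\|_{L^\infty L^2}\le C(R_*)\eta,\qquad\|k\|_{L^2H^1}+\|k\|_{L^4Y}\le C(R_*).
\]
Since $\|k\|_Y\lesssim\|k\|_2^\gamma\|k\|_{H^1}^\theta$, we obtain
\[
\|\chi_{R_*}F(u)\|_{L^1([t_*,1];Y')}\le\|k\|_{L^2Y}\|k\|_{L^4Y}^2\le C(R_*)\eta^\gamma.
\]
By \eqref{past}, we can choose $t_0$ so that $\mathbf{III}$ has norm at most $C(R_*)\eta^\gamma$.

Taking $R_*$ large and then $\eta$ small, we make the sum of the three norms at most $\sigma_0$. The conclusion follows from \eqref{small}.
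\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Cover a compact subset of $\dot H^s$ by finitely many balls of radius $\eta/2$ with centers $\phi\in C_c^\infty$. For small $\lambda$, each $\phi^\lambda$ is supported in $B_1$ and $\|\phi^\lambda\|_2=\lambda^s\|\phi\|_2\le\eta/2$. Proposition \ref{Main} then gives $\|u\|_{S([\lambda^{-2},\infty))}\le1$ for all $H^1$ solutions with data in the compact set. The proof of Theorem \ref{T2} (a) gives a uniform bound on $[0,\lambda^{-2}]$. By time reversal, Lemma \ref{Red} applies with $\mathcal H=\dot H^s$ and $I=\R$.
\end{proof}

\end{document}
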